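\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newcommand{\Oh}{\mathscr O}
\newcommand{\M}{\mathscr M}
\newcommand{\E}{\mathscr E}
\newcommand{\V}{\mathscr V}
\newcommand{\U}{\mathscr U}
\newcommand{\Pe}{\mathbb P}
\newcommand{\g}{\mathfrak g}
\newcommand{\fa}{\mathfrak a}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}

\theoremstyle{plain}
\newtheorem{Thm}{\sc Theorem}[subsection]
\newtheorem{Prop}[Thm]{\sc Proposition}
\newtheorem{Lem}[Thm]{\sc Lemma}
\newtheorem{Cor}[Thm]{\sc Corollary}
\newtheorem*{MThm}{\sc Main Theorem}
\newtheorem*{Cor*}{\sc Corollary}
\theoremstyle{remark}
\newtheorem*{Rem*}{Remark}

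\begin{document}

\title{Irreducibility of Moduli Spaces for Principal Bundles\\ on Surfaces in Every Positive Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a simply connected almost simple group and $X$ a smooth projective surface over an algebraically closed field of characteristic $p>0$. We prove that the moduli space of stable principal $G$-bundles on $X$ with large second Chern class is a non-empty, irreducible, normal variety of the expected dimension. If $X$ lifts to characteristic zero, so do all these bundles. There is no restriction on $p$.
\end{abstract}

\tableofcontents

\section{Introduction}

G\'omez, Langer, Schmitt, and Sols \cite{GLSS} constructed moduli spaces for stable principal bundles on smooth projective varieties in any characteristic. Over a curve of genus at least two, the spaces attached to a simply connected group are irreducible and normal, since the stack of all bundles is smooth and connected. In higher dimensions, the deformation theory is obstructed. The introduction of \cite{GLSS} names the geometry of these spaces, beginning with their non-emptiness, as the next problem. In this article, we treat that problem for surfaces.

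The model is the theory of vector bundles on a complex surface. Donaldson \cite{Do} and Zuo \cite{Zuo} showed that the moduli spaces in rank two are generically smooth when $c_2$ is large. Gieseker and Li \cite{GL1}, \cite{GL2} and O'Grady \cite{OG} proved that, in any rank, they become irreducible, and Langer \cite{La4} extended this to positive characteristic.

For general structure groups, Balaji \cite{Ba} proved existence results and built a Donaldson--Uhlenbeck compactification in characteristic zero. Framed bundles on the plane are studied in \cite{BFG}, and a stack theoretic approach to the spaces of \cite{GLSS} is given in \cite{GHZ}. We know of no published irreducibility theorem for general groups on arbitrary surfaces.

\subsection{The geometry of the moduli spaces}

Let $(X,H)$ be a smooth polarized projective surface over an algebraically closed field $k$ of characteristic $p>0$. Let $G$ be a simply connected almost simple group of dimension $d$ with dual Coxeter number $h$. The \emph{charge} of a principal $G$-bundle $E$ on $X$ is $c(E):=c_2(\ad E)/2h$. It is an integer. For a bundle of charge $c$, we have
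$$
e(c):=2hc-d\cdot\chi(\Oh_X)=-\chi(\ad E).
$$
(Semi)stability is always understood in the sense of Ramanathan. Let $\M_c$ be the stack of semistable $G$-bundles of charge $c$. We call $E$ \emph{good}, if $H^2(X,\ad E)=0$.

\begin{MThm}
There is an integer $c_0=c_0(X,H,G)$, such that, for every integer $c\ge c_0$, the stack $\M_c$ is a non-empty, irreducible, normal local complete intersection of dimension $e(c)$. The codimension of the locus of bundles which are not good or not stable tends to infinity with $c$.

In particular, the moduli space of stable principal $G$-bundles of charge $c\ge c_0$ from \cite{GLSS} is an irreducible normal variety of dimension $e(c)$.
\end{MThm}

\begin{Cor*}
Let $\Lambda$ be a complete discrete valuation ring with residue field $k$, and let $\mathscr X$ be a smooth projective $\Lambda$-scheme with special fiber $X$. Every semistable $G$-bundle on $X$ of charge $c\ge c_0$ lifts to $\mathscr X_{\Lambda'}$, for some finite extension $\Lambda'$ of $\Lambda$.
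\end{Cor*}

\begin{Rem*}
The theorem includes the bad primes, e.g., $E_8$ in characteristic $2$, $3$, and $5$, and the primes at which there are exceptional isogenies. It does not cover groups which are not simply connected, and we give no explicit value for $c_0$. Nor do we settle the question from \cite{GLSS} whether the moduli spaces of singular principal bundles are projective.
\end{Rem*}

\subsection{The method}

The plan is that of Gieseker, Li, and O'Grady. One shows that most bundles are good, that every component of large charge degenerates to a component of smaller charge, and that the finitely many components of small charge eventually merge. For principal bundles in small characteristic, each of these steps needs a different argument.

The obstructed locus is estimated in Section \ref{sec:Obs} by restriction to curves. The estimate rests on an inequality for stabilizers in the coadjoint representation, which resembles the measuring argument of Chermak and Delgado for finite groups \cite{CD}. These stabilizers may be non-reduced, so that their Lie algebras are too large. We correct this by extracting $p$-th roots of sections with control on their degrees (Lemma \ref{lem:Roots}).

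In Section \ref{sec:Deg}, degenerations are described by rational curves in the affine Gra\ss mannian. Combs come from the theory of rationally connected varieties (compare \cite{DHS}), and the fixed point argument is that of Kim and Pandharipande \cite{KP}.

The semistable reduction theorem of \cite{GLSS} requires $p$ to be large. In Section \ref{sec:Theta}, we prove the version which we need for all $p$. It uses Langton's modification (see \cite{He} and \cite{AHH} for principal bundles on curves) and a maximum principle. Theta functions, employed as by Le Potier and Li \cite{Li}, replace the Donaldson--Uhlenbeck space.

\subsection{Notation}

We may assume that $H$ is very ample and that $k$ is uncountable. Fix a maximal torus and a Borel subgroup $T\subset B\subset G$. For a $G$-module $V$, the associated vector bundle is $V(E)$; in particular, $\ad E=\g(E)$ and $\ad^*E=\g^*(E)$. A \emph{constant} is a number which depends neither on the bundle nor on its charge. Dimensions of constructible subsets of stacks are taken in the sense of stacks.

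Let $E$ be a $G$-bundle on $X$ or on a smooth projective curve. A reduction to a maximal parabolic subgroup at the generic point defines a saturated subsheaf $\mathfrak p\subset\ad E$. We let $\delta(E)$ be the minimum of $-\deg(\mathfrak p)$ over all these reductions. Thus, $E$ is semistable if $\delta(E)\ge0$, and stable if $\delta(E)>0$.

\section{Preliminaries}

\subsection{Results from the literature}
\label{sub:Lit}

We will use the following facts. All of them hold in every characteristic.

\smallskip\noindent
(F1) \emph{Boundedness} (\cite{La1}, \cite{La2}, \cite{La3}). Let $V$ be a representation of a reductive group on which the radical acts by scalars. Then, $\mu_{\max}(V(E))-\mu(V(E))$ is bounded by a constant for semistable $E$. Torsion free sheaves with fixed Hilbert polynomial and bounded $\mu_{\max}$ form a bounded family. A torsion free sheaf $\mathscr F$ of bounded rank and bounded $\mu_{\max}$ satisfies, uniformly for $n\ge1$,
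$$
h^0(\mathscr F(n))\le \rk(\mathscr F)\cdot H^2\cdot n^2/2+O(n).
$$
In particular, $\M_c$ is of finite type, and there is a constant $b_0$ with $h^0(\ad E),h^2(\ad E)\le b_0$ for semistable $E$. Hence, $\M_c$ is empty for $c\ll0$, and its components have dimension between $e(c)$ and $e(c)+b_0$.

\smallskip\noindent
(F2) \emph{The canonical reduction} (\cite{Be}; see \cite{La3} for higher dimensions). Fix a faithful $G$-module $V$. A non-trivial one parameter subgroup $\mu$ gives a grading $V=\bigoplus V_i$ and the parabolic subgroup $P(\mu)$ which preserves all $V_{\ge i}$. Put $\|\mu\|^2:=\sum i^2\dim V_i$. A rational reduction $\sigma$ of $E$ to $P(\mu)$ defines saturated subsheaves $V_{\ge i}(\sigma)\subseteq V(E)$. Set
$$
\deg(\sigma,\mu):=\sum_i\deg V_{\ge i}(\sigma),\qquad
I(E):=\max\Bigl\{\,0,\ \sup_{\sigma,\mu}\frac{\deg(\sigma,\mu)}{\|\mu\|}\,\Bigr\}.
$$
If $E$ is not semistable, the supremum is positive and attained at the canonical reduction. The Levi bundle of this reduction is semistable. The $G$-bundle ${\rm gr}(E)$ induced from it satisfies $I({\rm gr}(E))=I(E)$. By (F1), a bound for $I(E)$ gives a bound for $\mu_{\max}(V(E))$.

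\smallskip\noindent
(F3) \emph{Restriction} \cite{Gu}. A semistable $G$-bundle on $X$ is semistable on some smooth curve in $|nH|$, for some $n$.

\smallskip\noindent
(F4) \emph{Generic triviality} \cite{DHS}. Every $G$-torsor over the function field of a surface over an algebraically closed field is trivial. Note also that a generically trivial $G$-torsor over a discrete valuation ring is trivial, because $G/B$ is proper.

\smallskip\noindent
(F5) \emph{Purity} (\cite{CS}, Th\'eor\`eme 6.13). On a regular scheme, a $G$-bundle which is defined outside a closed subset of codimension at least two extends uniquely over the points of codimension two.

\smallskip\noindent
(F6) \emph{Curves.} Let $\Gamma$ be a smooth projective curve. The stack $\Bun(\Gamma)$ of $G$-bundles is smooth and connected of dimension $d(g(\Gamma)-1)$, and its Picard group is $\mathbb Z$ \cite{Fa}. The semistable bundles have a quasi-projective coarse moduli space $M(\Gamma)$ \cite{GLSS}.

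\subsection{Restriction to curves}

For a smooth curve $\Gamma\in|mH|$, restricting and saturating $\mathfrak p$ shows
\begin{equation}
\label{eq:Delta}
\delta(E_{|\Gamma})\le m\cdot\delta(E).
\end{equation}

\begin{Lem}
\label{lem:Mult}
Let $\Gamma\in|mH|$ be smooth and $j\ge1$. If $\delta(E_{|\Gamma})\ge s$, then $\delta(E_{|\Gamma'})\ge js$ for general $\Gamma'\in|jmH|$. If $\mu_{\max}(\ad E_{|\Gamma})\le s$, then $\mu_{\max}(\ad E_{|\Gamma'})\le js$ for general $\Gamma'\in|jmH|$.
\end{Lem}

\begin{proof}
Both hypotheses are lower bounds for the degree of a relatively ample line bundle on the sections of certain flag bundles. Let a smooth curve with a section specialize to a nodal curve. The limit of the section as a stable map consists of one section over each component and of curves in the fibers. So, the degrees of the limit sections add up to at most the original degree.

For $j=1$, this shows that the hypotheses are open conditions on $\Gamma$. In general, specialize $\Gamma'$ to a union of $j$ general members of $|mH|$.
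\end{proof}

On a curve of genus $g$, the stack of $P$-bundles with $\deg(\mathfrak p)=-t$ has dimension $\dim(P)(g-1)+t$. Therefore,
\begin{equation}
\label{eq:Codim}
{\rm codim}\bigl(\{\,\delta<s\,\}\subset\Bun(\Gamma)\bigr)>\min_P\ \dim(G/P)\cdot(g-1)-s,
\end{equation}
the minimum being taken over the maximal parabolic subgroups. The locus $\{\,\delta\ge s\,\}$ is of finite type, also in families of curves. Hence, the codimension of $\{\,\mu_{\max}(\ad)>s\,\}$ tends to infinity with $s$, uniformly in any bounded family of curves.

\begin{Lem}
\label{lem:Dim}
Let $D\subset X$ be an integral curve with normalization $\nu\colon\Gamma\lra D$. Let $\Sigma\subseteq\M_c$ be a constructible subset on which $h^2(\ad E(-D))\le\eta$. If the image of $\Sigma$ in $\Bun(\Gamma)$ has codimension at least $r$, then
$$
\dim\Sigma\le e(c)+\eta-r.
$$
\end{Lem}

\begin{proof}
The fibers of $\Bun(X)\lra\Bun(\Gamma)$ are controlled by the complex $\ad E\otimes[\Oh_X\to\nu_*\Oh_\Gamma]$. Their dimension is at most $h^1-h^0=-\chi+h^2$. Here, $-\chi=e(c)-\dim\Bun(\Gamma)$, and the second hypercohomology is a quotient of $H^2(\ad E(-D))$.
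\end{proof}

\begin{Cor}
\label{cor:Unst}
Given $b$ and $N$, there is a constant $s$ with the following property. Outside a subset of $\M_c$ of dimension at most $e(c)-N$, one has $\mu_{\max}(\nu^*\ad E)\le s$ on the normalization of every integral curve of degree at most $b$.
\end{Cor}

\begin{proof}
These curves and their normalizations form bounded families. By (F1), we may take a constant for $\eta$. Now, choose $s$ so large that $r$ exceeds the sum of $N$, $\eta$, and the dimension of the family of curves.
\end{proof}

\subsection{Stabilizers in the coadjoint representation}

\begin{Lem}
\label{lem:Stab}
Let $0\subsetneq\fa\subsetneq\g^*$ be a subspace and $Z\subseteq G$ its pointwise stabilizer. Then,
$$
\dim\fa+\dim Z<d.
$$
\end{Lem}

\begin{proof}
The dimension of $Z$ is upper semicontinuous on the Gra\ss mannian. By Borel's fixed point theorem, we may assume that $\fa$ is $B$-stable. Write $\fa=\fa_0\oplus\bigoplus_{\alpha\in A}(\g^*)_\alpha$, for a set $A$ of roots.

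Since $G$ is simply connected, the simple coroots $h_i$ form a basis of ${\rm Lie}(T)$. If $\phi\in\fa_0$ and $\phi(h_i)\ne0$, then a general translate of $\phi$ under the root group $U_{\alpha_i}$ has a non-zero component of weight $\alpha_i$, so that $\alpha_i\in A$. It follows that $A\neq\varnothing$ and $\dim\fa_0\le\rk A$, where $\rk A$ is the rank of the lattice spanned by $A$.

The group $Z^0_{\rm red}$ is normalized by $T$. Its dimension is thus $\dim(Z\cap T)$ plus the number of root groups which it contains. Clearly, $\dim(Z\cap T)\le\dim T-\rk A$. Let $A'$ be the set of roots $\gamma$ with $U_{-\gamma}\not\subset Z$. If $U_{-\gamma}$ fixes a non-zero vector of weight $\alpha$, then $(\alpha,\gamma)\le0$. So, $A'$ contains every root which has positive scalar product with an element of $A$. In particular, $A\subseteq A'$ and
$$
d-\dim Z-\dim\fa\ \ge\ \#(A'\setminus A)+(\rk A-\dim\fa_0).
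$$

If $A$ consists of all roots, the second summand is positive, because $\fa\ne\g^*$. Suppose that $A$ is a proper subset and that $G$ has rank at least two. Any two roots are then connected by a chain of roots with acute consecutive angles; it suffices to see this in the irreducible systems of rank two. Hence, $A'\ne A$.

Finally, let $G=\SL_2$ and $A$ be a proper subset. By $B$-stability, $A=\{\alpha_1\}$. If $\fa_0=0$, the second summand is positive. Otherwise, $U_{\alpha_1}$ does not fix $\fa_0$, and $-\alpha_1\in A'\setminus A$.
\end{proof}

\subsection{Non-reduced stabilizers}

Tangent space computations see the Lie algebra of a stabilizer, and Lemma \ref{lem:Stab} fails for Lie algebras, e.g., for $\SL_2$ in characteristic two. The next result bridges this gap.

\begin{Lem}
\label{lem:Roots}
Given a $G$-module $W$ and an integer $a$, there are a $G$-module $U$ and an integer $a'$ with the following property. Let $E$ be semistable and $\phi\in H^0(W(E)(a))$. Suppose that the value of $\phi$ at the geometric generic point of $X$ has a stabilizer of dimension $z$. Then, there exists $\psi\in H^0(U(E)(a'))$, such that
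$$
\ad E\lra U(E)(a'),\qquad x\longmapsto x\cdot\psi,
$$
has generic rank at least $d-z$.
\end{Lem}

\begin{proof}
Let $\Omega\supseteq k$ be algebraically closed, $w\in W\otimes\Omega$, and $q$ a power of $p$. Let $A(w,l,q)\subset\Omega[G]$ be the space of functions whose $q$-th power has the form $g\mapsto Q(g^{-1}w)$, for a polynomial $Q$ of degree at most $l$. This space is stable under right translations. We say that $(l,q)$ \emph{suffices for $w$}, if the differentials of its members at $1\in G$ span a space of dimension at least $d-\dim G_w$.

Some pair suffices for a given $w$. Indeed, the field of functions invariant under left translation by $(G_w)_{\rm red}$ is purely inseparable over the function field of the orbit. If $f^q=Q_1/Q_2$, then $f=(fQ_2)/Q_2$. So, this field is generated by $A(w,l,q)$, for suitable $l$ and $q$. The quotient map by $(G_w)_{\rm red}$ is smooth. Thus, the differentials have the required rank at a general point and, by right translation, at $1$.

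The condition on $w$ is constructible. It persists if we replace $(l,q)$ by $(l',q')$ with $q'\ge q$ and $l'\ge lq'/q$. By noetherian induction, one pair $(l,q)$ suffices for all $w$.

Let $U_1\subset k[G]$ be the span of all functions $g\mapsto Q(g^{-1}w)$ with $\deg Q\le l$ and $w\in W$. Put $U_0:=\{\,f\,|\,f^q\in U_1\,\}$ and $U_0^q:=\{\,f^q\,|\,f\in U_0\,\}$. These are finite dimensional $G$-modules for left translation. If $F$ denotes the $q$-th power Frobenius of $X$, then $U_0^q(E)=F^*U_0(E)$. Substituting $\phi$ into polynomials gives a homomorphism
$$
\mathscr S:=\bigoplus_{i=0}^l\Sym^i(W^*)\otimes\Oh_X(-ia)\lra U_1(E).
$$
Let $\mathscr K\subseteq\mathscr S$ be the preimage of $F^*U_0(E)$. The quotient $\mathscr S/\mathscr K$ embeds into $(U_1/U_0^q)(E)$. Hence, it is torsion free, and its degree is bounded from above, by (F1). By Grothendieck's lemma (\cite{HL}, Lemma 1.7.9), the sheaves $\mathscr K$ form a bounded family. So, $\mathscr K(a_1)$ is globally generated for a constant $a_1$. Its sections map to
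$$
H^0\bigl(F^*U_0(E)(a_1)\bigr)=H^0\bigl(U_0(E)\otimes F_*\Oh_X(a_1)\bigr).
$$

Embed $F_*\Oh_X(a_1)$ into a sum of copies of some $\Oh_X(a')$. At the generic point, one of the above sections reads $\sum c_jf_j^q$, where $(c_j)$ is a basis of $k(X)$ over $k(X)^q$. Its components under the embedding are sections of $U_0(E)(a')$ which span the same space as the $f_j$. Consequently, at the geometric generic point, the span of $H^0(U_0(E)(a'))$ contains $A(\phi,l,q)$.

An element of $\g$ which kills this span is annihilated by the differentials at $1$ of all members of $A(\phi,l,q)$. Take $U:=U_0^{\oplus\dim U_0}$, and let $\psi$ be a tuple of sections which generates the span.
\end{proof}

\section{The obstructed locus}
\label{sec:Obs}

\subsection{The main estimate}

\begin{Thm}
\label{thm:Obs}
Given $m$ and $N$, the locus of those $E\in\M_c$ with $H^0(\ad^*E(m))\ne0$ has dimension at most $e(c)-N$, for all large $c$.
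\end{Thm}

\begin{proof}
By Corollary \ref{cor:Unst}, we may restrict to bundles with $\mu_{\max}(\ad E_{|\Gamma})\le s_0$ on smooth curves $\Gamma\in|H|$, for a constant $s_0$. Choose integers $\max\{m,1\}=a_0<a_1<\cdots<a_d$. Each $a_{i+1}$ will have to be large in terms of $a_i$, $s_0$, and $N$. Let $\rho(a)$ be the rank of the subsheaf of $\ad^*E(a)$ generated by its global sections. We have $\rho(a_0)\ge1$.

\smallskip\noindent\emph{First case: $\rho(a_d)=d$.}
Put $b:=a_d$. There is an injection $\Oh_X^{\oplus d}\lra\ad^*E(b)$. Its cokernel $\mathscr Q$ is annihilated by the equation of a divisor $D_1+\cdots+D_t\in|dbH|$, with integral and not necessarily distinct $D_j$. By Corollary \ref{cor:Unst}, we may assume $\mu_{\min}(\nu^*\ad^*E)\ge-s$ on the normalization of each $D_j$, for a constant $s$.

The sheaf $\mathscr Q$ has a filtration whose $j$-th graded piece $\mathscr Q_j$ is a quotient of
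$$
\mathscr W_j:=\ad^*E(bH-D_1-\cdots-D_{j-1})_{|D_j}.
$$
The vector bundle $\mathscr Q'_j:=\nu^*\mathscr Q_j/{\rm torsion}$ is a quotient of $\nu^*\mathscr W_j$, so that $\chi(\mathscr Q_j')$ is bounded from below by a constant. The map $\mathscr Q_j\lra\nu_*\mathscr Q_j'$ has a kernel of finite length. Its cokernel is a quotient of $\mathscr W_j\otimes(\nu_*\Oh/\Oh)$ and therefore of bounded length.

Thus, $\chi(\ad^*E(b))=d\chi(\Oh_X)+\sum\chi(\mathscr Q_j)$ is bounded from below. By Riemann--Roch, $c$ is bounded from above. So, for large $c$, this case occurs only on the loci which we have discarded.

\smallskip\noindent\emph{Second case: $\rho(a_d)<d$.}
There is an $i$ with $\rho(a_i)=\rho(a_{i+1})=:\rho$. We fix $i$ and $\rho$. Let $\mathscr A\subset\ad^*E$ be the saturated subsheaf of rank $\rho$ defined by $H^0(\ad^*E(a_i))$. Fix $\kappa$ with $\omega_X\subset\Oh_X(\kappa)$, and put $n:=a_{i+1}-\kappa$. A smooth curve $C\in|nH|$ has genus $g=H^2n^2/2+O(n)$. All sections of $\ad^*E(a_{i+1})$ lie in $\mathscr A(a_{i+1})$. So, Serre duality and (F1) give
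\begin{equation}
\label{eq:h2}
h^2(\ad E(-C))\le h^0(\mathscr A(a_{i+1}))\le\rho g+O(n).
\end{equation}
Here and below, the implied constants depend on $a_i$ and $s_0$, but not on $n$.

Let $\phi$ be a tuple of $\rho$ sections of $\ad^*E(a_i)$ which generically span $\mathscr A(a_i)$. By Lemma \ref{lem:Stab}, its generic stabilizer has dimension at most $d-\rho-1$. Lemma \ref{lem:Roots} provides $\psi\in H^0(U(E)(a'))$, such that $x\mapsto x\cdot\psi$ has generic rank at least $\rho+1$. For general $C$, this remains true on $C$, and $\mu_{\max}(\ad E_{|C})\le ns_0$, by Lemma \ref{lem:Mult}. These conditions are constructible. After decomposing our locus into finitely many pieces $\Sigma$, we may use a single curve $C$ on each piece.

Let $\mathscr P$ be the stack of pairs $(F,\psi)$, where $F$ is a $G$-bundle on $C$ and $\psi\in H^0(U(F)(a'))$, which satisfy these two conditions. Let $\mathscr K$, $\mathscr J$, and $\mathscr Q$ be the kernel, the image, and the cokernel of $\ad F\lra U(F)(a')$. This complex controls the deformations of the pair, so that
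$$
\dim_{(F,\psi)}\mathscr P\le-\chi(\mathscr K)+h^0(\mathscr Q).
$$

The slopes of $\ad F$ are $O(n)$. We may assume the same for $U(F)(a')$. Indeed, Lemma \ref{lem:Mult} holds with the same proof for $U(E)$, and the $G$-bundles on a fixed smooth $\Gamma\in|H|$ with $\mu_{\max}(\ad)\le s_0$ form a bounded family. We add this condition to the definition of $\mathscr P$. Then, $-\deg\mathscr K=\deg\mathscr J=O(n)$, and every subsheaf of $\mathscr Q$ has degree at most $O(n)$. A globally generated sheaf on a curve has $h^0\le\deg+\rk$, whence $h^0(\mathscr Q)=O(n)$. We obtain
$$
\dim\mathscr P\le(d-\rho-1)g+O(n).
$$

The morphism $\mathscr P\lra\Bun(C)$ is representable, and its image contains the image of $\Sigma$. So, the latter has codimension at least $(\rho+1)g-O(n)$. By (\ref{eq:h2}) and Lemma \ref{lem:Dim},
$$
\dim\Sigma\le e(c)-g+O(n).
$$
This is at most $e(c)-N$, if $a_{i+1}$ was chosen large enough.
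\end{proof}

\subsection{Very stable bundles}

\begin{Cor}
\label{cor:VeryGood}
Given a line bundle $L$ and numbers $s>0$ and $N$, there are $m\ge2$ and a smooth curve $\Gamma\in|mH|$ with the following property. For large $c$, all bundles outside a closed subset of $\M_c$ of dimension at most $e(c)-N$ satisfy
$$
H^0(\ad^*E\otimes L)=0,\qquad\delta(E_{|\Gamma})\ge ms,\qquad\delta(E)\ge s.
$$
\end{Cor}

\begin{proof}
Choose $m$ with $g(\Gamma)-1-ms\ge \max\{N,0\}$. By Theorem \ref{thm:Obs}, we may assume that $H^0(\ad^*E\otimes L)$ and $H^2(\ad E(-\Gamma))$ vanish. Now, apply (\ref{eq:Codim}), Lemma \ref{lem:Dim} with $\eta=0$, and (\ref{eq:Delta}).
\end{proof}

\section{Degenerations}
\label{sec:Deg}

\subsection{The basic definitions}

Let $R:=k[[\pi]]$, with quotient field $K$. We will freely replace $R$ by its normalization in a finite extension of $K$. A \emph{degeneration} is a $G$-bundle $\E$ on $X_R\setminus Z$, where $Z$ is a finite subset of the special fiber $X_0$. We always take $Z$ minimal. We also call $\E$ a \emph{model} of its generic fiber $E_K$.

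By (F5), the restriction of $\E$ to $X_0\setminus Z$ extends to a $G$-bundle $E_0$ on $X$, the \emph{hull}. By (F4), we may assume that $\E$ is trivial on an open subset of $X_R$ which meets $X_0$.

Let $\U(X)$ be the stack of all good $G$-bundles on $X$. It is smooth, so that its connected components are irreducible.

\begin{Lem}
\label{lem:Join}
Let $E_1,\dots,E_l$ be $G$-bundles on $X$, and let $t_1,\dots,t_l\in k$ be distinct. There is a $G$-bundle on the complement of a finite subset of $X\times\mathbb A^1$ whose hull at $t_i$ is $E_i$, $i=1,\dots,l$.
\end{Lem}

\begin{proof}
By (F4), all the $E_i$ are trivial outside a divisor $D$ and near each generic point $\eta$ of $D$. Let $g_{i,\eta}\in G(k(X))$ be the transition functions. The group $G(k(X))$ is generated by root elements. By interpolation, there is $g_\eta\in G(k(X)[t])$ with $g_\eta(t_i)=g_{i,\eta}$ for all $i$.

Choose a neighborhood $X_\eta$ of $\eta$ which meets no other component of $D$, such that $g_\eta$ is regular on $(X_\eta\setminus D)\times\mathbb A^1$. Glue the trivial bundles on $X_\eta\times\mathbb A^1$ and $(X\setminus D)\times\mathbb A^1$ by means of $g_\eta$, and apply (F5).
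\end{proof}

\subsection{Combs}

Fix a general pencil in $|mH|$, for some $m\ge2$. Let $\widetilde X\lra\Pe^1$ be the blow-up of its base points, with fibers $C_t$. Pullback is an open immersion $\U(X)\lra\U(\widetilde X)$. Hence, it is injective on connected components.

Let $\mathfrak M$ be the stack of pairs which consist of a nodal curve $Y$ of genus zero with a map $Y\lra\Pe^1$ of degree one and a $G$-bundle $E$ on $X_Y:=\widetilde X\times_{\Pe^1}Y$. Define the charge of such a pair by $e(c)=-\chi(X_Y,\ad E)$. It is locally constant.

Let $\mathfrak M^\circ$ be the open substack where $H^2(X_Y,\ad E)=0$. It is smooth over the stack of the maps $Y\lra\Pe^1$. The latter stack is smooth and contains the isomorphisms as a dense open subset. Therefore, $\mathfrak M^\circ$ is smooth and $\U(\widetilde X)$ is dense in it. We identify their sets of connected components.

The modifications of a $G$-bundle on a smooth curve at a point $x$ form a copy $\Gr_x$ of the affine Gra\ss mannian (see \cite{Fa}). An Iwahori group has exactly one fixed point in $\Gr_x$, the base point, and preserves exactly one irreducible curve $\ell\cong\Pe^1$. We call the translates of $\ell$ under the loop group \emph{lines}. The inverse determinant of cohomology of the adjoint bundle has degree $2h$ on a line \cite{KNR}.

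Let $(Y,E)\in\mathfrak M$, and let $y\in Y$ be a smooth point over which the fiber $C_t$ is smooth. Take a map from $\Pe^1$ to a finite product $\prod_x\Gr_x$ of modifications of $E_{|C_t}$ which sends $0$ to the base point. We may attach this $\Pe^1$ to $Y$ at $y$. The new adjoint bundle is an extension of the old one by a sheaf $\ad_{|C_t\times\Pe^1}(-C_t\times\{0\})$. This sheaf has no second cohomology, by Serre duality, since the bundle is trivial on $\{x'\}\times\Pe^1$ for general $x'$. So, attaching preserves $\mathfrak M^\circ$. Attaching a line raises the charge by one.

A line to be attached is specified by $y$, by $x$, and by jets of a local coordinate and of a trivialization at $x$. These data form a stack which is smooth and surjective over $\mathfrak M^\circ$ and has irreducible fibers over $\U(\widetilde X)$. Thus, attaching a line defines a map
$$
u\colon\pi_0(\mathfrak M^\circ)\lra\pi_0(\mathfrak M^\circ).
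$$

A \emph{comb with handle $E$} is obtained from a $G$-bundle $E$ on $\widetilde X$ by attaching trees of rational curves at finitely many smooth fibers $C_t$. Each tree comes with a map to a finite product $\prod_x\Gr_x$ of modifications of $E_{|C_t}$ which sends the point of attachment to the base point.

\begin{Lem}
\label{lem:Comb}
A comb with handle $E$ has charge $c(E)+j$, for an integer $j$ which is at least the number of non-constant trees. If $E$ is good, the comb lies in the component $u^j[E]$.
\end{Lem}

\begin{proof}
If $E$ is good, all combs with handle $E$ lie in $\mathfrak M^\circ$. We may therefore deform the comb among such combs. A contraction of unstable constant components deforms to an isomorphism. So, we may assume that every tree is a non-constant stable map with one marked point.

Such a map lies in the projective moduli space \cite{AO} of based stable maps to a product of Schubert varieties. A product of Iwahori groups acts on this space through a connected solvable algebraic group. By Borel's fixed point theorem, we may deform each tree to one with invariant image. Then, every non-constant component maps onto the line $\ell$ in one of the factors. Let $j$ be the sum of the degrees of these maps. This proves the first assertion.

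For the second one, use induction on $j$. If $j>0$, choose a component which has only one special point. It is non-constant. Keeping the value at that point fixed, deform its map to $\ell$ until a tail of degree one breaks off. The comb now arises by attaching a line to a comb of charge $c(E)+j-1$.
\end{proof}

\subsection{The component of a degeneration}

Let $\E$ be a degeneration which is trivial on the open subset $X'\subset X_R$ meeting $X_0$. We call the pencil \emph{adapted} to $\E$, if $Z$ contains no base point and the members through the points of $Z$ are distinct, smooth, and meet $X'$. A general pencil is adapted to any finite collection of degenerations.

\begin{Prop}
\label{prop:Deg}
For every degeneration, $j:=c(E_K)-c(E_0)$ is an integer with $j\ge\#Z$. If $E_0$ is good, then so is $E_K$, and $[E_K]=u^j[E_0]$ for every adapted pencil.
\end{Prop}

\begin{proof}
Let $C_t$ be the fiber through a point of $Z$, and let $S$ be the spectrum of the local ring of $\Pe^1_R$ at the point $t$ of the special fiber. The complement of the preimage of $X'$ in the smooth curve $\widetilde X_S\lra S$ is finite over $S$. It is thus contained in a relative effective Cartier divisor $D$.

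The bundle $\E$ and its trivialization define, over the complement of the closed point of $S$, a section of the Beilinson--Drinfeld Gra\ss mannian of $D$. This Gra\ss mannian is ind-projective over $S$, and its closed fiber is a finite product $\prod_x\Gr_x$. The section does not extend to $S$, since $Z$ is minimal.

Resolve these sections by blowing up $\Pe^1_R$, and apply semistable reduction to the resulting family of rational curves. We obtain an $R$-valued point of $\mathfrak M$ with generic point $E_K$. Its special point is a comb with handle $E_0$ and $\#Z$ non-constant trees. Conclude by Lemma \ref{lem:Comb}.
\end{proof}

Joining a given bundle to the trivial one by Lemma \ref{lem:Join}, we see in particular that charges are integers.

\section{Theta functions and semistable reduction}
\label{sec:Theta}

\subsection{Limits of theta functions}

Fix a faithful $G$-module $V$. For a smooth curve $\Gamma$ of genus at least two, let $\lambda_\Gamma$ be the line bundle on $\Bun(\Gamma)$ with fibers $\det R\Gamma(V(F))^{-1}$.

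The unstable locus has codimension at least two, by (\ref{eq:Codim}). So, the pullback of a very ample line bundle on $M(\Gamma)$ extends to $\Bun(\Gamma)$, together with its sections. By (F6), a positive power of it is a positive power of $\lambda_\Gamma$. Hence, for sufficiently divisible $r$, finitely many sections of $\lambda_\Gamma^r$ define an embedding of $M(\Gamma)$. We call them \emph{theta functions}. Any $\dim M(\Gamma)+1$ general linear combinations of them have no common zero on the semistable locus.

Fix $n'>0$ and set, for a flat family $\mathscr F$ of sheaves on $X$,
$$
\lambda(\mathscr F):=\det R\Gamma(\mathscr F)^{-1}\otimes\det R\Gamma(\mathscr F(-n')).
$$
Let $D=j\Gamma\in|n'H|$, with $\Gamma$ as above and $j\ge1$, and choose an equation $f$ of $D$. Multiplication by $f$ identifies $\lambda(\mathscr F)$ with $\det R\Gamma(\mathscr F\otimes^L\Oh_D)^{-1}$. For $\mathscr F=V(E)$, filter $\Oh_D$ by the powers of the ideal of $\Gamma$. Since $V(E)$ has trivial determinant, this identifies $\lambda(V(E))$ with $\lambda_\Gamma^j$. Thus, a section $\theta$ of $\lambda_\Gamma^{jr}$ gives an element $\theta(E)\in\lambda(V(E))^r$.

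For a degeneration $\E$, let $\V$ be the reflexive extension of $V(\E)$ to $X_R$. It is flat over $R$. It fails to be locally free exactly at the points of $Z$, because $\GL(V)/G$ is affine. Its special fiber $\V_0$ is torsion free with double dual $V(E_0)$. Let $z=\sum m_x\cdot x$ be the cycle of $V(E_0)/\V_0$. Its support is $Z$.

\begin{Lem}
\label{lem:Theta}
The element $\theta(E_K)$ lies in the lattice $\lambda(\V)^r$. Its reduction modulo $\pi$ is
$$
\theta(E_0)\cdot\prod_{x\in Z}f(x)^{r m_x},
$$
under an identification which does not depend on $D$, $f$, or $\theta$.
\end{Lem}

\begin{proof}
Put $\mathscr T:=V(E_0)/\V_0$, so that $\lambda(V(E_0))=\lambda(\V_0)\otimes\lambda(\mathscr T)$. If $D$ misses $Z$, then $\E$ is a $G$-bundle along $\Gamma_R$, and $\theta(E_K)$ is integral. The identifications defined by $f$ for $\V_0$ and for $V(E_0)$ differ by the determinant of $f\colon\mathscr T(-n')\lra\mathscr T$. This determinant is $\prod f(x)^{m_x}$.

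If $D$ meets $Z$, we must show that $\theta(E_K)\in\pi\lambda(\V)^r$. By (F5), the restriction of $\E$ to $\Gamma_R\setminus Z$ extends to a $G$-bundle $\mathscr F$ on $\Gamma_R$. The element $\theta(E_K)$ lies in the lattice defined by $\mathscr F$. The map $\V_{|\Gamma_R}\lra V(\mathscr F)$ is injective, with a cokernel of finite length $l>0$. So, that lattice equals $\pi^{jlr}\lambda(\V)^r$.
\end{proof}

\subsection{The semistable reduction theorem}

\begin{Thm}
\label{thm:SSR}
Let $E_K$ be a $G$-bundle on $X_K$ with finite automorphism group. Assume that $\theta(E_K)\ne0$ for some theta function. After a finite extension of $K$, the bundle $E_K$ has a model with semistable hull.
\end{Thm}

\begin{proof}
We consider models over all finite extensions of $K$, and extend the valuation of $K$ to them. By (F4) and (F5), there exists a model. Let $I_0$ be the value of the function $I$ from (F2) on its hull. Call a model \emph{admissible}, if $I(E_0)\le I_0$. For any model, let $v(\E)$ be the valuation of $\theta(E_K)$ with respect to $\lambda(\V)^r$. By Lemma \ref{lem:Theta}, $v(\E)\ge0$.

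\smallskip\noindent\emph{Step 1: $v$ attains its minimum on the admissible models.}
The sheaves $\V_0$ of admissible models form a bounded family, by (F1) and (F2). As in \cite{GLSS}, Section 5.3, there is a scheme $\mathfrak H$ of finite type which parameterizes singular principal $G$-bundles whose sheaf satisfies the corresponding bound on $\mu_{\max}$, together with a basis for the sections of a fixed twist of that sheaf. A group $\GL_N$ acts on $\mathfrak H$ by change of the basis.

The orbit map $(\GL_N)_K\lra\mathfrak H_K$ of $E_K$ is quasi-finite. Take the closure of its image in $\mathfrak H_R$, and let $Y$ be the normalization of this closure in the function field of $(\GL_N)_K$. The scheme $Y$ is normal, flat, and of finite type over $R$, and it contains $(\GL_N)_K$ as an open subset.

A point of $Y$ with values in a finite extension of $R$ and with generic point in $(\GL_N)_K$ defines a model. Every admissible model arises in this way. The element $\theta(E_K)$ trivializes $\lambda^r$ on $(\GL_N)_K$. It is therefore a rational section $\vartheta$ of $\lambda^r$ on $Y$, and $v(\E)$ is the valuation of $\vartheta$ at the corresponding point.

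No horizontal pole of $\vartheta$ meets the special fiber. Otherwise, we could choose an integral point on that pole whose generic point is not on a zero of $\vartheta$. Approximating it $\pi$-adically by points of $\GL_N(\overline K)$, we would find models with $v<0$.

For a component $Y_i$ of the special fiber, put $v_i:=\ord_{Y_i}(\vartheta)/\ord_{Y_i}(\pi)$. If a model has the special point $y$, then normality gives
$$
v(\E)\ge\min\{\,v_i\,|\,y\in Y_i\,\}.
$$
Rational reductions specialize, and the degrees of the sheaves $V_{\ge i}(\sigma)$ do not decrease in the process. So, $I$ does not decrease under specialization. If the model is admissible, every $Y_i$ through $y$ thus has $I\le I_0$ at its geometric generic point.

Among the components with this property, choose one with minimal $v_i$. Since $Y$ is flat, there is an integral point through a very general closed point of $Y_i$. It defines an admissible model with $v=v_i$. This proves the claim.

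\smallskip\noindent\emph{Step 2: the hull of a minimizing model is semistable.}
Suppose it is not, and let $(\sigma,\mu)$ be its canonical reduction. Away from a finite subset of $X_0$, we may describe $\E$ \'etale locally along $X_0$ by transition functions $g$ which lie in $P(\mu)$ modulo $\pi$.

Adjoin $\pi'=\pi^{1/M}$, where $M$ exceeds all weights of $\mu$ on $\g$. The functions $\mu(\pi')\,g\,\mu(\pi')^{-1}$ are regular, and they reduce to the Levi parts of the reductions of the $g$. So, they define a model $\E'$ with hull ${\rm gr}(E_0)$. By (F2), it is admissible.

Locally, $\V'=\sum_i\pi'^{-i}V_{\ge i}$. Computing on a curve in $|n'H|$ which avoids the finite set, we find
$$
\lambda(\V')=\pi'^{\,n'\deg(\sigma,\mu)}\cdot\lambda(\V).
$$
Since $\deg(\sigma,\mu)>0$, we have $v(\E')<v(\E)$, a contradiction.
\end{proof}

\section{The proof of the main theorem}

Let $S_c$ be the set of connected components of $\U(X)$ which contain a semistable bundle of charge $c$. By (F1), $S_c$ is finite, and it is empty for $c\ll0$.

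Fix a smooth curve $C\in|nH|$ with $C^2>g(C)\ge2$. We call $E$ \emph{very good}, if
$$
H^0\bigl(\ad^*E\otimes\omega_X(2C)\bigr)=0\qquad\hbox{and}\qquad\delta(E)\ge2d\cdot(C\cdot H).
$$
We say that $W\in S_c$ \emph{descends}, if there is a degeneration with generic fiber in $W$, with $Z\ne\varnothing$, and with a good and semistable hull. The hull then has charge less than $c$, by Proposition \ref{prop:Deg}.

\subsection{Modifications along a curve}

The next lemma is the analog for principal bundles of O'Grady's construction with elementary transformations \cite{OG}.

\begin{Lem}
\label{lem:OG}
If $W$ contains a very good bundle $E$ whose restriction to $C$ is not semistable, then $W$ descends.
\end{Lem}

\begin{proof}
Let $\sigma$ be a reduction of $E_{|C}$ with $\deg(\mathfrak p)>0$ to the maximal parabolic subgroup $P$ of the simple root $\alpha_i$. Let $\mathfrak u$ be the sum of the root spaces in which $\alpha_i$ has the same coefficient as in the highest root. This is a $P$-module. Its determinant and the determinant of ${\rm Lie}(P)$ are positive multiples of the same fundamental weight. Hence, $\deg\mathfrak u(\sigma)>0$.

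Let $\mathsf Q\subset G(k[[t]])$ be the preimage of $P$, and let $\mathsf P\supset\mathsf Q$ be the maximal parahoric subgroup of the vertex $i$. The quotient $\mathsf P/\mathsf Q$ is a flag variety. It embeds into the affine Gra\ss mannian, and its tangent space at the base point is $t^{-1}\mathfrak u$.

The Bruhat--Tits group schemes of $\mathsf P$ and $\mathsf Q$ over $\mathbb A^1$ are equivariant for the scaling of $t$. Pulling them back by local equations of $C$, we get smooth group schemes on $X$ which equal $G$ outside $C$. The scheme of $\mathsf Q$ is a dilatation along $C$ both of $G$ and of the scheme of $\mathsf P$. So, a $\mathsf Q$-torsor is the same as a $G$-bundle with a reduction to $P$ over $C$. It is also the same as a $\mathsf P$-torsor with a section of its $(\mathsf P/\mathsf Q)$-bundle over $C$ (see \cite{MRR}).

Thus, $(E,\sigma)$ defines a $(\mathsf P/\mathsf Q)$-bundle $Y\lra C$ and a section $\tau_0$ with normal bundle $\mathscr N=\mathfrak u(\sigma)\otimes\Oh_C(C)$. Every section $\tau$ of $Y$ defines a $G$-bundle $E_\tau$ which agrees with $E$ outside $C$, and $E_{\tau_0}=E$. Both $\g[[t]]$ and ${\rm Lie}(\mathsf P)$ lie between ${\rm Lie}(\mathsf Q)$ and $t^{-1}{\rm Lie}(\mathsf Q)$. Therefore,
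$$
\ad E(-2C)\subseteq\ad E_\tau\subseteq\ad E(2C).
$$
Since $E$ is very good, every $E_\tau$ is good and semistable.

For $x\in C$, we have $\chi(\mathscr N(-x))\ge\rk(\mathscr N)\cdot(C^2-g(C))>0$. So, $\tau_0$ belongs to a non-constant family of sections with a fixed value at $x$, parameterized by a smooth connected curve. By the rigidity lemma, the family acquires points of indeterminacy over some point of the completion of this curve. There, we obtain a degeneration with generic fiber in $W$ and with a hull of the form $E_\tau$.

It remains to see that $Z\neq\varnothing$. Suppose that the $G$-bundle extends over a point of indeterminacy. Write the completed local ring of $X_R$ at this point as $k[[s,\pi,t]]$, where $t$ is an equation of $C$. The comparison with $E$ then defines a morphism from $\Spec k[[s,\pi]]$ to the affine Gra\ss mannian. It factorizes over the closed subvariety $\mathsf P/\mathsf Q$ and extends the family of sections, a contradiction.
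\end{proof}

\subsection{Components of large charge descend}

\begin{Prop}
\label{prop:Descend}
There is an integer $c_1$, such that every $W\in S_c$ with $c\ge c_1$ descends.
\end{Prop}

\begin{proof}
Put $N_0:=\dim M(C)+1$. Let $\mathscr L$ be the set of pairs $(E_0,z)$ of the following kind: $E_0$ is a semistable bundle of charge $c-j$, for some $j\ge0$, and $z$ is an effective zero cycle, supported in at most $j$ points, whose degree is the difference between the values of $c_2(V(\cdot))$ in charge $c$ and in charge $c-j$. This is a bounded family. By Proposition \ref{prop:Deg}, a model with semistable hull of a bundle of charge $c$ gives a pair in $\mathscr L$.

\smallskip\noindent\emph{Step 1: counting parameters.}
For fixed $j$, the isomorphy classes of pairs depend on at most
$$
e(c-j)+2b_0+2j=e(c)+2b_0-(2h-2)j
$$
parameters. As $h\ge2$, this is less than $e(c)-N_0$ as soon as $j$ exceeds a constant. For the remaining values of $j$, we apply Corollary \ref{cor:VeryGood}. We find that, for large $c$,
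\begin{equation}
\label{eq:Bad}
\begin{array}{c}
\hbox{the pairs in which $E_0$ is not very good}\\
\hbox{depend on less than $e(c)-N_0$ parameters.}
\end{array}
\end{equation}
We may also assume that $e(c)\ge N_0$ and that a general member of $W$ is stable on some smooth curve $\Gamma\in|mH|$.

\smallskip\noindent\emph{Step 2: the theta map.}
Now, fix $c$ and $W$. By (F3), Lemma \ref{lem:Mult}, and boundedness, there is a multiple $n'$ of $n$, such that every $E_0$ occurring in $\mathscr L$ is semistable on a general member of $|n'H|$. We take $n'$ large and divisible by $m$. By quasi-compactness, there are smooth curves $D_1,\dots,D_l\in|n'H|$ with the following properties.
\begin{itemize}
\item For every $(E_0,z)\in\mathscr L$, some $D_i$ misses $z$, and $E_0$ is semistable on that $D_i$.
\item On a dense open subset $W^\circ\subseteq W$, the bundle $E_{|D_1}$ is stable, and $H^i(\ad E(-D_1))=0$ for $i=0,1$.
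\end{itemize}
Put $D_0:=(n'/n)\cdot C$, and let $f_i$ be an equation of $D_i$. For a common $r$, choose theta functions $\theta_{i,s}$ with values in $\lambda^r$. For $i\ge1$, they shall embed $M(D_i)$. For $i=0$, take $N_0$ functions without a common zero on the semistable bundles on $C$. Define
$$
\Theta(E_0,z):=\Bigl[\ \theta_{i,s}(E_0)\cdot\prod_x f_i(x)^{rm_x}\ \Bigr]_{i,s}.
$$
By the first property, this is a point of a projective space, for every pair in $\mathscr L$.

By the second property, the members of $W^\circ$ have finite automorphism groups, and $W^\circ\lra M(D_1)$ is quasi-finite. Hence, the closure $\overline W$ of $\Theta(W^\circ,0)$ is a projective variety of dimension $e(c)$.

Every closed point of $\overline W$ is the specialization of $\Theta(E_K,0)$, for a $K$-valued point $E_K$ of $W^\circ$. By Theorem \ref{thm:SSR}, $E_K$ has a model with semistable hull. By Lemma \ref{lem:Theta}, the given point equals $\Theta(E_0,z)$, for the pair of this model.

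\smallskip\noindent\emph{Step 3: conclusion.}
The $N_0$ coordinates with $i=0$ vanish on a non-empty subvariety of $\overline W$ of dimension at least $e(c)-N_0$. By (\ref{eq:Bad}), some point of it comes from a model with a very good hull $E_0$. If $z\ne0$, then $W$ descends. If $z=0$, then $E_0$ lies in $W$, and all $\theta_{0,s}(E_0)$ vanish. So, $E_0$ is not semistable on $C$, and $W$ descends by Lemma \ref{lem:OG}.
\end{proof}

\subsection{Conclusion of the proof}

\subsubsection{The local structure}

Every component of $\M_c$ has dimension at least $e(c)$. By Corollary \ref{cor:VeryGood}, the good stable bundles are dense for large $c$, and the codimension of their complement tends to infinity. Thus, $\M_c$ has pure dimension $e(c)$.

The hull of the deformation functor of $E$ is defined by $h^2(\ad E)$ equations in $h^1(\ad E)$ variables, and its dimension is now $h^1(\ad E)-h^2(\ad E)$. So, $\M_c$ is a local complete intersection. Being smooth in codimension one, it is normal. Moreover, its irreducible components correspond to the elements of $S_c$.

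\subsubsection{Irreducibility}

The set $\bigcup_{c<c_1}S_c$ is finite. Choose bundles $E_1,\dots,E_l$ in its members and join them by Lemma \ref{lem:Join}. By Proposition \ref{prop:Deg}, the general member of the resulting family is good. Let $W^*$ be its component in $\U(X)$ and $c^*$ its charge.

Suppose $c\ge\max\{c_1,c^*\}$ and $W,W'\in S_c$. Applying Proposition \ref{prop:Descend} repeatedly, we find chains of degenerations which lead from $W$ and $W'$ to the components of some $E_i$ and $E_{i'}$, respectively. Choose one pencil which is adapted to all these degenerations and to the $l$ degenerations from $W^*$. Proposition \ref{prop:Deg} gives
$$
W=u^{c-c(E_i)}[E_i]=u^{c-c^*}\bigl(u^{c^*-c(E_i)}[E_i]\bigr)=u^{c-c^*}(W^*).
$$
The same holds for $W'$. Hence, $W=W'$.

\subsubsection{Non-emptiness}

The Serre construction for a finite set of points gives $\SL_2$-bundles on $\Pe^2$ with arbitrarily large $c_2$ which are trivial on a general line. Pull them back by a general linear projection $X\lra\Pe^2$, and extend the structure group along a root homomorphism $\SL_2\lra G$. By (\ref{eq:Delta}), we obtain semistable $G$-bundles of arbitrarily large charge. By Corollary \ref{cor:VeryGood}, there is thus a good bundle $E$ which is stable on a general member of $|mH|$, for some $m\ge2$.

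Take a general pencil in $|mH|$, attach $j$ lines to $E$ at general points, and deform the comb to a bundle on $\widetilde X$. This bundle is trivial on the exceptional curves and stable on a general fiber, because both conditions are open. So, it is the pullback of a stable bundle on $X$ of charge $c(E)+j$. This shows that $\M_c\ne\varnothing$ for all large $c$.

Finally, the moduli space of stable bundles from \cite{GLSS} is a geometric quotient of a scheme which is a principal $\GL_N$-bundle over the stable locus of $\M_c$. It is therefore irreducible and normal of dimension $e(c)$.\qed

\subsubsection{Proof of the corollary}

The hull of the functor of deformations of $E$ over $\mathscr X$ is the quotient of a power series ring over $\Lambda$ in $h^1(\ad E)$ variables by $h^2(\ad E)$ equations. We have seen that its special fiber has dimension $h^1(\ad E)-h^2(\ad E)$. The equations and a uniformizer of $\Lambda$ thus form a regular sequence, and the hull is flat over $\Lambda$. Hence, it has a point with values in a finite extension $\Lambda'$ of $\Lambda$. The corresponding formal $G$-bundle is algebraic, by Grothendieck's existence theorem.\qed

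\end{document}
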